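\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\begin{document}

\title{Vanishing at a point for equations modeled on H\"ormander vector fields: an exponential lower bound with time measurable coefficients, and a flat harmonic function in step three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study heat-type equations built on real analytic H\"ormander vector fields, with coefficients which are analytic in space and only measurable in time. We prove that, at a given time, a solution either vanishes identically or has size at least $\exp(-r^{-\gamma})$ on the small balls of radius $r$ around a given point. This strengthens Bony's unique continuation theorem, also for stationary equations. We then show that the exponential cannot be replaced by any power of $r$, already for a sublaplacian in step three: on the Carnot group of $2$-jets of curves in $\R^3$ there is a nonzero entire harmonic function with a zero of infinite order.
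\end{abstract}

Let $X_1,\dots,X_q$ be real analytic vector fields satisfying H\"ormander's condition, for instance the generators of a Carnot group $\G$, and consider
\begin{equation}\label{op}
\mathcal L=\sum_{i,j=1}^q a_{ij}(t,x)X_iX_j+\sum_{i=1}^q a_i(t,x)X_i+a_0(t,x)-\partial_t ,
\end{equation}
where the coefficients are real, and the matrix $\{a_{ij}\}$ is symmetric with
\begin{equation}\label{ell}
\nu|\xi|^2\le\sum_{i,j=1}^q a_{ij}(t,x)\xi_i\xi_j\le\nu^{-1}|\xi|^2\qquad(\xi\in\R^q).
\end{equation}
No regularity in $t$ is assumed. Krylov \cite{K}, and Bramanti \cite{Br} for coefficients $a_{ij}(t)$ on Carnot groups, proved that solutions to equations of this kind are smooth in $x$. For the operator $\sum a_{ij}(t)\partial_{x_i}\partial_{x_j}-\partial_t$ much more is true: $u(t,\cdot)$ is analytic, so its Taylor series at one point determines it. For H\"ormander operators analyticity may fail \cite{BG,Ch}, and we ask to what extent a solution is still determined by its behavior at one point. We prove two results.

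\begin{itemize}
\item If the coefficients are analytic in $x$, uniformly in $t$, then every solution with $u(t_0,\cdot)\not\equiv0$ satisfies
\[
\sup_{|x-x_0|\le r}|u(t_0,x)|\ge\exp(-r^{-\gamma})\quad\text{for small }r,
\]
where $\gamma$ depends only on the vector fields, $x_0$ and $\nu$ (Theorem \ref{lower}). There is no restriction on the step, and no group structure is needed.

\item On a Carnot group of step three and dimension ten, the equation $\sum X_i^2u=0$ has a nonzero entire solution such that $u(g)=O(\exp(-\|g\|^{-\gamma}))$ as $g\to0$. Here $\gamma<3$ can be prescribed (Theorem \ref{flat}). Hence strong unique continuation fails on some Carnot group of every step $s\ge3$, and on every free Carnot group of step at least three and rank at least four (Corollary \ref{cor}).
\end{itemize}

Let us compare these statements with the literature. Bony \cite{Bo} proved that, for analytic H\"ormander vector fields, a solution to $\sum X_i^2u=0$ on a connected open set cannot vanish on an open subset unless it is zero. Bahouri \cite{Ba} showed that a smooth potential can destroy this property. Laurent and L\'eautaud \cite{LL} obtained quantitative forms of Bony's theorem, with observation on a fixed open set, for eigenfunctions and for evolution equations governed by a time independent operator.

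Vanishing at a single point was studied by Garofalo and Lanconelli \cite{GL} on the Heisenberg group, and by Garofalo and Rotz \cite{GR} on general Carnot groups. The results in arbitrary step, including the later ones in \cite{Ban,AK}, require a bound on the so-called discrepancy of the solution. Without such a hypothesis, strong unique continuation holds on M\'etivier groups, where harmonic functions are analytic. Whether it holds for harmonic functions on every Carnot group, and whether their Almgren frequency is locally bounded, is posed as a fundamental open question in \cite{GR} and again in \cite{G}. Theorem \ref{flat} shows that the answer is negative in step three. Theorem \ref{lower} gives a substitute which needs no hypothesis on the solution. We do not determine the best exponent $\gamma$ in it.

The proof of Theorem \ref{lower} uses neither a frequency function nor a Carleman estimate. We show that exponential smallness of a Gaussian regularization of $u(t_0,\cdot)$ passes from one dyadic scale to the next, losing only a constant factor in the exponent. The idea of propagating smallness of the low frequencies alone is due to Tataru, and is developed in \cite{LL}; see also \cite{T}. Lemma \ref{micro} adapts H\"ormander's proof of microlocal analytic regularity \cite[Section 8.6]{H}, and Lemma \ref{prop} adapts Sjöstrand's proof of the microlocal Holmgren theorem \cite{S}.

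For Theorem \ref{flat} we superpose separated solutions, as in the examples of nonanalyticity \cite{BG,Ch}. Their profile solves one of the ordinary differential equations of Gilioli and Treves \cite{GT}. To cancel all Taylor coefficients we need a measure with vanishing moments, as in Stieltjes' classical example. The difficulty is that separated solutions grow exponentially with the frequency, while an exponentially decaying measure is determined by the full set of its moments. We overcome it by averaging over the orthogonal group, after which only a sparse set of moments in \emph{two} variables matters. We then prove that this moment problem is indeterminate on a cone where the growth is under control.

\section{Preliminaries about H\"ormander vector fields}

A \emph{Carnot group} $\G=(\R^N,\circ,D_r)$ is a Lie group with automorphisms
\begin{equation}\label{dil}
D_r(x)=(r^{\alpha_1}x_1,\dots,r^{\alpha_N}x_N),\qquad r>0,\quad \alpha_k\in\{1,\dots,s\},
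\end{equation}
whose Lie algebra is generated by the left invariant $1$-homogeneous vector fields. The largest $\alpha_k$ is its \emph{step}. If $X_1,\dots,X_q$ is a basis of these fields, $q$ is the \emph{rank}, $L=\sum X_i^2$ is a \emph{sublaplacian}, and solutions to $Lu=0$ are called \emph{harmonic}. We use the homogeneous norm $\|x\|=\max_k|x_k|^{1/\alpha_k}$. Euclidean balls are denoted by $B(x,r)$, and $B_r=B(0,r)$. On $\mathbb C^n$, the expressions $z\cdot w$ and $z^2=z\cdot z$ are always bilinear.

A family of functions on an open set is \emph{uniformly analytic} if every point has a complex neighborhood to which all of them extend holomorphically, with a common bound.

\begin{definition}
Let $A(t)$ be a second order operator on $\Omega\subset\R^N$, with real coefficients which are measurable in $t$ and uniformly analytic in $x$. A \emph{solution} to $\partial_tu=A(t)u$ on $[-T,0]\times\Omega$ is a continuous real function such that
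\[
\int\big(u(t_2,x)-u(t_1,x)\big)\phi(x)\,dx=\int_{t_1}^{t_2}\!\!\int u\,A(t)^*\phi\,dx\,dt
\]
for all $\phi\in C_0^\infty(\Omega)$ and $-T\le t_1<t_2\le0$. Here $A(t)^*$ is the transpose of $A(t)$.
\end{definition}

By approximation with step functions, one may also use test functions with fixed compact support which are Lipschitz in $t$ with values in $C^2$, adding the term with $\partial_t\phi$.

We need two known results. The first combines \cite[Th\'eor\`eme 2.1]{Bo} with Chow's connectivity theorem.

\begin{proposition}\label{bony}
Let $Y_1,\dots,Y_q$ be smooth vector fields satisfying H\"ormander's condition on a connected open set $U$, and let $F\subset U$ be relatively closed. Assume that $Y_i(x)\cdot e=0$ for all $i$ whenever $x\in F$, $|e|=1$ and $B(x+\rho e,\rho)\subset U\setminus F$ for some $\rho>0$. Then $F=\emptyset$ or $F=U$.
\end{proposition}

\begin{proposition}[{see \cite[Sections 4, 5]{Be}}]\label{nilp}
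Let $X_1,\dots,X_q$ be analytic and satisfy H\"ormander's condition at $x_0$. There are analytic coordinates centered at $x_0$ and dilations (\ref{dil}) with the following property. The fields $X_i^r$ defined by
\[
X_i^r(f\circ D_r)=r\,(X_if)\circ D_r
\]
converge, as $r\to0$, to polynomial vector fields $Y_i$ satisfying H\"ormander's condition on $\R^N$.
\end{proposition}

Expanding the coefficients in power series shows that the convergence is locally uniform on $\mathbb C^N$. At the origin of a Carnot group, $X_i^r=X_i=Y_i$.

Finally, for measurable $v:\R^N\to[-1,1]$ and $h>0$ we define the entire function
\[
G_hv(z)=(2\pi h)^{-N/2}\int e^{-(z-y)^2/(2h)}v(y)\,dy,\qquad z\in\mathbb C^N .
\]
We have $|G_hv|\le1$ on $\R^N$ and $G_{h+h'}=G_hG_{h'}$. If $|v|\le m$ on $B(x,d)$, with $0\le d\le2$, then for $h\le1$ and $\xi\in\R^N$
\begin{equation}\label{tail}
|G_hv(x+i\xi)|\le e^{|\xi|^2/(2h)}\big(m+C_Nh^{-N/2}e^{-d^2/(2h)}\big).
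\end{equation}

\section{The exponential lower bound for operators with $t$-measurable coefficients}

In this section we prove the following.

\begin{theorem}\label{lower}
Let $X_1,\dots,X_q$ be real analytic vector fields satisfying H\"ormander's condition on a connected open set $\Omega\subset\R^N$. For every $x_0\in\Omega$ and $\nu\in(0,1]$ there is $\gamma>0$ with the following property.

Let the coefficients of (\ref{op}) be measurable in $t$, uniformly analytic in $x$, and satisfy (\ref{ell}). If $u$ solves $\mathcal Lu=0$ on $[-T,0]\times\Omega$, then either $u(0,\cdot)\equiv0$ in $\Omega$, or
\begin{equation}\label{lb}
\sup_{B(x_0,r)}|u(0,\cdot)|\ge\exp(-r^{-\gamma})\quad\text{for all sufficiently small }r>0.
\end{equation}
\end{theorem}

We will obtain uniformity under rescaling by arguing with sequences.

\begin{definition}
Let $Y_1,\dots,Y_q$ be smooth H\"ormander vector fields on a connected open set $U$. A sequence of measurable functions $v_j:\R^N\to[-1,1]$ is \emph{admissible} if $v_j=u_j(0,\cdot)$ on $U$, where, for some $T,\nu>0$:

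(i) $u_j$ solves $\partial_tu_j=A_j(t)u_j$ and $|u_j|\le1$ on $[-T,0]\times U$;

(ii) the coefficients of all the operators $A_j(t)$ form a uniformly analytic family;

(iii) the second order coefficients $c^j_{kl}$ of $A_j$ satisfy
\[
\sum_{k,l}c^j_{kl}(t,x)\xi_k\xi_l\ge\nu\sum_i(Y_i(x)\cdot\xi)^2-\varepsilon_j|\xi|^2,\qquad\varepsilon_j\to0 .
\]
A vector $\xi\in\R^N$ is \emph{noncharacteristic} at $x$ if $Y_i(x)\cdot\xi\neq0$ for some $i$.
\end{definition}

The equation enters only through the next lemma.

\begin{lemma}\label{micro}
Let $\{v_j\}$ be admissible and let $\xi_0$ be noncharacteristic at $x_0\in U$. There are $c,h_0>0$ and $j_0$ such that
\[
h\log|G_hv_j(z)|\le\tfrac12|\operatorname{Im}z|^2-c
\]
whenever $|z-x_0-i\xi_0|\le c$, $h\le h_0$ and $j\ge j_0$.
\end{lemma}

\begin{proof}
We take $j$ large and omit it; no constant will depend on it. By (iii),
\[
p(t):=\sum_{k,l} c_{kl}(-t,x_0)\xi_{0,k}\xi_{0,l}\ge p_0>0 .
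\]
Put $\varphi(y)=-(z-y)^2/2$ and
\[
R(t)=e^{-\varphi/h}A(-t)^*e^{\varphi/h}+h^{-2}p(t)=h^{-2}R_0+h^{-1}R_1+R_2 .
\]
Here $R_m$ is a differential operator in $y$ of order $m$, with uniformly analytic coefficients for bounded $z$, and
\[
R_0=\sum_{k,l} c_{kl}(-t,y)(z-y)_k(z-y)_l+p(t)
\]
vanishes at $y=x_0$, $z=x_0+i\xi_0$. Let $\varepsilon=\min(p_0/2,e^{-2})$. Fix a small $\delta>0$ such that $|R_0|\le\varepsilon/2$ for $|y-x_0|\le4\delta$ and $|z-x_0-i\xi_0|\le\delta$.

By \cite[Theorem 1.4.2]{H} there are $\chi_n\in C_0^\infty(B(x_0,4\delta))$, equal to $1$ on $B(x_0,2\delta)$, such that $0\le\chi_n\le1$ and
\[
|\partial^\alpha\chi_n|\le(Kn)^{|\alpha|}\quad\text{for }|\alpha|\le2n .
\]
The constant $K$ is independent of $n$, and we are free to increase it. For $f$ supported in $B(x_0,4\delta)$ and $m\le2n$, let
\[
\|f\|_m=\max_{|\alpha|\le m}(Kn)^{-|\alpha|}\sup|\partial^\alpha f| .
\]
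If $g$ is a coefficient of $R_0$, $R_1$ or $R_2$, Cauchy's estimates give $\binom\alpha\beta|\partial^\beta g|\le C(Cn)^{|\beta|}$ for $|\alpha|\le2n$. By Leibniz' rule, for $K$ large,
\[
\|gf\|_m\le\Big(\sup_{B(x_0,4\delta)}|g|+C/K\Big)\|f\|_m .
\]
Hence
\[
h^2\|R(t)f\|_{m-2}\le\Big(\frac\varepsilon2+\frac CK+ChKn+C(hKn)^2\Big)\|f\|_m\le\varepsilon\|f\|_m ,
\]
provided that we fix $K$ large and then take $n=\lfloor\eta/h\rfloor$ with a small fixed $\eta>0$.

Define $f_0=\chi_n$ and $f_{k+1}(t)=\int_0^tR(\tau)f_k(\tau)\,d\tau$. By induction,
\[
\|f_k(t)\|_{2(n-k)}\le\frac{(\varepsilon t/h^2)^k}{k!}\qquad(k\le n).
\]
Set
\[
\Phi(t,y)=\exp\Big(\frac{\varphi(y)}h-\frac1{h^2}\int_0^tp\Big),\qquad w=\Phi\sum_{k<n}f_k .
\]
Then $(\partial_t-A(-t)^*)w=-\Phi R(t)f_{n-1}$, so the equation for $u$ gives
\[
\frac d{dt}\int u(-t,y)\,w(t,y)\,dy=-\int u(-t,y)\,\Phi R(t)f_{n-1}\,dy .
\]
We integrate from $0$ to $nh^2$, which is less than $T$ for small $h$, and find
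\[
\Big|\int ve^{\varphi/h}\chi_n\,dy\Big|\le Ce^{|\operatorname{Im}z|^2/(2h)}\Big(e^{-(p_0-\varepsilon)n}+\frac{(\varepsilon n)^n}{n!}\Big).
\]
The last factor is at most $e^{-p_0n/2}+e^{-n}$. On the support of $1-\chi_n$ we have $|y-\operatorname{Re}z|\ge\delta$, so the remaining part of $G_hv(z)$ is bounded by (\ref{tail}) with $m=0$, $d=\delta$. The lemma follows.
\end{proof}

Given an admissible sequence and positive numbers $h_j\to0$, call $x\in U$ \emph{negligible} if there are $K\ge1$, $c>0$ and a real neighborhood of $x$ on which
\begin{equation}\label{negl}
|G_{Kh_j}v_j|\le e^{-c/h_j}\quad\text{for all large }j.
\end{equation}
Negligible points form an open set. By the semigroup property and (\ref{tail}), $K$ can be increased at the cost of shrinking $c$ and the neighborhood. Therefore (\ref{negl}) holds with a single pair $K,c$ on any compact set of negligible points.

\begin{lemma}\label{prop}
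If one point of $U$ is negligible, then all points of $U$ are.
\end{lemma}

\begin{proof}
By Proposition \ref{bony} it suffices to prove the following: if $e$ is a unit vector, noncharacteristic at $x_0\in U$, and $B(x_0+\rho e,\rho)$ consists of negligible points, then $x_0$ is negligible.

Let $c<1$ be a constant for which Lemma \ref{micro} holds with both $\xi_0=e$ and $\xi_0=-e$. Fix $0<a<\min(\rho,c/2)$. For $0<\varepsilon<a$ consider the rectangle
\[
Q=\{\zeta=\sigma+i\tau:\ -\varepsilon\le\sigma\le a,\ |\tau|\le1\}
\]
and the harmonic function
\[
H(\zeta)=\sin\Big(\frac{\pi(\sigma+\varepsilon)}{a+\varepsilon}\Big)\frac{\cosh(\pi\tau/(a+\varepsilon))}{\cosh(\pi/(a+\varepsilon))} .
\]
Since $H(0)/\varepsilon$ has a positive limit as $\varepsilon\to0$, we can fix $\varepsilon$ so that
\begin{equation}\label{hopf}
\varepsilon^2-\tfrac c2H(0)<0 .
\end{equation}
Let $\delta=\varepsilon^2/4$, and let (\ref{negl}) hold with constants $K_0,c_0$ on the closure of the ball $B'=B(x_0+\rho e,\rho-\delta)$. For $K>K_0$ and real $x$ with $|x-x_0|\le\delta$, put
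\[
V(\zeta)=Kh_j\log|G_{Kh_j}v_j(x+\zeta e)|+\tfrac12\operatorname{Re}\zeta^2 .
\]
This function is subharmonic.

For $2\delta<\sigma\le a$, the ball $B(x+\sigma e,\sigma-2\delta)$ lies in $B'$. Write $G_{Kh_j}=G_{(K-K_0)h_j}G_{K_0h_j}$ and apply (\ref{tail}) to the function $G_{K_0h_j}v_j$. We get
\[
V(\zeta)\le\frac{K_0}{2(K-K_0)}+\frac{\sigma^2}2+\max\Big(-Kc_0,\,-\frac{(\sigma-2\delta)_+^2}2\Big)+o(1)
\]
as $j\to\infty$, uniformly in $x$ and $\zeta\in Q$. On $Q$ we have $\sigma^2-(\sigma-2\delta)_+^2\le\varepsilon^2$. So we can fix $K$ such that $V\le\varepsilon^2$ on $Q$ for all large $j$.

On the sides $\tau=\pm1$, Lemma \ref{micro} gives $V\le-c+\sigma^2/2\le-c/2$ for large $j$. On these sides $H\le1$, and on the other two $H=0$. Thus $V\le\varepsilon^2-\frac c2H$ on $\partial Q$, and hence in $Q$. At $\zeta=0$, by (\ref{hopf}), this is (\ref{negl}) on $B(x_0,\delta)$.
\end{proof}

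We now use the coordinates and dilations of Proposition \ref{nilp}, and take $U=B_{2^{s+2}}$. For small $r$, let $\mathcal V_r$ be the set of measurable $v:\R^N\to[-1,1]$ such that $v=u(0,\cdot)$ on $U$ for some $u$ with the following properties:

\begin{itemize}
\item $|u|\le1$ on $[-1,0]\times U$, and there $u$ solves an equation of the form (\ref{op}), (\ref{ell}) with $X_i^r$ in place of $X_i$;
\item the coefficients $a_{ij},a_i,a_0$ of this equation are measurable in $t$, and are holomorphic and bounded by $2/\nu$ for $x$ in the complex ball of radius $2^{s+3}$.
\end{itemize}

\begin{lemma}[Passage to the next scale]\label{scale}
There is $K\ge2$, depending only on the vector fields, $x_0$ and $\nu$, such that for $r\le1/K$, $h\le1/K^2$ and $v\in\mathcal V_r$,
\[
\sup_{B_1}|G_hv|\le e^{-1/h}\quad\Longrightarrow\quad\sup_{B_1}|G_{Kh}(v\circ D_2)|\le e^{-1/(Kh)} .
\]
\end{lemma}

\begin{proof}
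Otherwise, for every large integer $K=j$ there are $r_j,h_j,v_j$ violating the statement. Since $r_j\to0$, the sequence $\{v_j\}$ is admissible for the limit fields $Y_i$. The origin is negligible. By Lemma \ref{prop} there are $K_0,c_0$ such that, for large $j$,
\[
|G_{K_0h_j}v_j|\le e^{-c_0/h_j}\quad\text{on }B_{3\cdot2^s}.
\]

Put $k=jh_j\le1/j$. The number $G_k(v_j\circ D_2)(x)$ is the mean of $v_j$ for the Gaussian measure with center $D_2x$ and covariance $kD_2^2$. For $j\ge K_0$ this covariance equals $K_0h_jI+\Sigma$, with $0\le\Sigma\le4^skI$. So, if $Z$ is a standard Gaussian vector,
\[
G_k(v_j\circ D_2)(x)=\mathbb E\,\big(G_{K_0h_j}v_j\big)(D_2x+\Sigma^{1/2}Z).
\]
For $x\in B_1$ the point $D_2x+\Sigma^{1/2}Z$ lies in $B_{3\cdot2^s}$, unless $|Z|>2/\sqrt k$. Hence
\[
\sup_{B_1}|G_k(v_j\circ D_2)|\le e^{-c_0j/k}+C_Nk^{-N/2}e^{-2/k}\le e^{-1/k}
\]
for large $j$, a contradiction.
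\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Take $K$ from Lemma \ref{scale}, and $\gamma$ with $2^\gamma>K$. Suppose that (\ref{lb}) fails for a sequence of radii tending to $0$.

Divide $u$ by a constant, at least $1$, so that $|u|\le1$ for $x$ in a neighborhood of $x_0$. In the coordinates of Proposition \ref{nilp}, let $v=u(0,\cdot)$ near the origin and $v=0$ elsewhere. The function $u(r^2t,D_rx)$ solves an equation built on the fields $X_i^r$, with coefficients $a_{ij}$, $ra_i$, $r^2a_0$ evaluated at $(r^2t,D_rx)$. By uniform analyticity and (\ref{ell}), there is $r_0\le1/K$ such that $v\circ D_r\in\mathcal V_r$ for all $r\le r_0$.

Put $v_n=v\circ D_{2^{-n}r_0}$, so that $v_n\circ D_2=v_{n-1}$. The change of coordinates is bi-Lipschitz near $x_0$, and $D_rB_3\subset B_{3r}$ for $r\le1$. So there is $C>0$ such that, for infinitely many $n$,
\[
\sup_{B_3}|v_n|\le e^{-2/h_n},\qquad h_n=C2^{-n\gamma}.
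\]
For large such $n$, (\ref{tail}) gives $\sup_{B_1}|G_{h_n}v_n|\le e^{-1/h_n}$. Since $K^nh_n\to0$, we can apply Lemma \ref{scale} $n$ times, obtaining
\[
\sup_{B_1}|G_{K^nh_n}v_0|\le\exp\big(-1/(K^nh_n)\big).
\]
Letting $n\to\infty$ we find $v_0=0$ on $B_1$. Thus $u(0,\cdot)$ vanishes near $x_0$.

Return to the original coordinates, and let $U'\Subset\Omega$ be a connected open set containing $x_0$. A small positive multiple of $u(0,\cdot)\mathbf 1_{U'}$ defines a constant admissible sequence on $U'$, with $Y_i=X_i$. For $h_j=1/j$ the point $x_0$ is negligible, by (\ref{tail}). By Lemma \ref{prop} every point of $U'$ is negligible, and so $u(0,\cdot)=0$ on $U'$. Such sets $U'$ exhaust $\Omega$.
\end{proof}

\begin{remark}
By \cite{Ba}, analyticity in $x$ cannot be replaced by smoothness. Moreover, $u(0,\cdot)\equiv0$ does not force $u$ to vanish at earlier times, as Tychonoff's solutions to the classical heat equation show. Taking $u$ and the coefficients independent of $t$, we obtain (\ref{lb}) for stationary equations, in particular for harmonic functions on any Carnot group.
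\end{remark}

\section{A flat harmonic function on a group of step three}

Write points of $\R^{10}$ as $g=(x,y_1,y_2,y_3)$, with $x\in\R$ and $y_k\in\R^3$. Define
\begin{align*}
g\circ g'&=(x+x',\ y_1+y_1',\ y_2+y_2'+xy_1',\ y_3+y_3'+2xy_2'+x^2y_1'),\\
D_rg&=(rx,\ ry_1,\ r^2y_2,\ r^3y_3).
\end{align*}
This is a Carnot group $\G$ of step three, the jet group $J^2(\R,\R^3)$. Its generators are
\[
X_j=\partial_{y_{1j}}+x\partial_{y_{2j}}+x^2\partial_{y_{3j}}\quad(j=1,2,3),\qquad X_4=\partial_x .
\]

\begin{theorem}\label{flat}
For every $\gamma\in(0,3)$ there is a real function $u\in C^\infty(\G)$, $u\not\equiv0$, such that
\[
Lu=\sum_{j=1}^4X_j^2u=0\quad\text{in }\G,
\]
all derivatives of $u$ vanish at the origin, and
\begin{equation}\label{decay}
|u(g)|\le C\exp(-\|g\|^{-\gamma})\quad\text{for }0<\|g\|\le1 .
\end{equation}
\end{theorem}

Let
\[
\Lambda=\{k\ge0:\ k\equiv0\text{ or }4\ (\mathrm{mod}\ 6)\},\qquad\Lambda'=\{0,4,8,\dots\},
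\]
and let $\mathcal P$ be the real linear span of the monomials $\mu^k\beta^l$ with $k\in\Lambda$, $l\in\Lambda'$. For $M>1$ we consider the truncated cone
\[
\Gamma_M=\{(\mu,\beta):\ \mu\ge1,\ M^{-1}\le\beta/\mu\le M\}.
\]
We first construct harmonic functions, depending on $(\mu,\beta)$, whose Taylor coefficients belong to $\mathcal P$. Then we construct a measure on $\Gamma_M$ which annihilates $\mathcal P$.

Let $\operatorname{Ai}$ be the Airy function, and set
\[
\psi(x)=x\operatorname{Ai}(x^2)-\operatorname{Ai}'(x^2).
\]
On $\R$ this is a real Schwartz function, with $\psi(0)\ne0$. On $\mathbb C$ it is entire, with $|\psi(x)|\le Ce^{C|x|^3}$. From $\operatorname{Ai}''(t)=t\operatorname{Ai}(t)$ we get $\psi'=\operatorname{Ai}(x^2)-2x^2\psi$, and then
\begin{equation}\label{ode}
\psi''=(4x^4-6x)\psi .
\end{equation}
The Taylor coefficients of $\psi$ at $0$ therefore satisfy $m(m-1)\psi_m=4\psi_{m-6}-6\psi_{m-3}$, where terms with a negative index are zero. In particular,
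\begin{equation}\label{gap}
\psi_m=0\quad\text{for }m\equiv2\ (\mathrm{mod}\ 3).
\end{equation}

For real $\mu\ne0$ and $\beta>0$, define three vectors in $\mathbb C^3$:
\[
\xi_1=\Big(-\frac{\beta^4}{4\mu^3},\ -\frac{3\mu^3}{\beta^2},\ i\sqrt{\frac{\beta^8}{16\mu^6}+\frac{9\mu^6}{\beta^4}}\,\Big),\qquad\xi_2=(0,\beta^2,0),\qquad\xi_3=(2\mu^3,0,0).
\]
The vector $\xi_k$ is positively homogeneous of degree $k$ in $(\mu,\beta)$, and only $\xi_1$ is not real. Their products are
\begin{equation}\label{gram}
\begin{aligned}
\xi_1^2&=0,&\xi_1\cdot\xi_2&=-3\mu^3,&\xi_1\cdot\xi_3&=-\beta^4/2,\\
\xi_2^2&=\beta^4,&\xi_2\cdot\xi_3&=0,&\xi_3^2&=4\mu^6 .
\end{aligned}
\end{equation}
With $dR$ the Haar probability measure on the orthogonal group $O(3)$, let
\[
v_{\mu,\beta}(g)=\psi(\mu x)\int_{O(3)}\exp\Big(i\sum_{k=1}^3R\xi_k\cdot y_k\Big)dR,\qquad w_{\mu,\beta}=v_{\mu,\beta}+v_{-\mu,\beta}.
\]

\begin{lemma}\label{modes}
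The functions $w_{\mu,\beta}$ are real and harmonic on $\G$. For every multiindex $\alpha$, the function $(\mu,\beta)\mapsto\partial^\alpha w_{\mu,\beta}(0)$ belongs to $\mathcal P$. For $(\mu,\beta)\in\Gamma_M$,
\begin{equation}\label{growth}
|\partial^\alpha w_{\mu,\beta}(g)|\le C_{\alpha,M}\,\mu^{3|\alpha|}e^{C_M\mu|y_1|}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{gram}), for every $R\in O(3)$,
\[
(R\xi_1+xR\xi_2+x^2R\xi_3)^2=4\mu^6x^4-6\mu^3x .
\]
The operator $X_1^2+X_2^2+X_3^2$ multiplies the exponential by minus this polynomial. By (\ref{ode}), $X_4^2$ multiplies $\psi(\mu x)$ by the polynomial itself. Hence $Lv_{\mu,\beta}=0$. The orthogonal matrix $\operatorname{diag}(-1,-1,1)$ maps each $\xi_k$ to $-\overline{\xi_k}$, so $v_{\mu,\beta}$ is real.

For $(|\mu|,\beta)\in\Gamma_M$ we have $|\xi_k|\le C_M|\mu|^k$. Since $\xi_2,\xi_3$ are real and all derivatives of $\psi$ are bounded on $\R$, (\ref{growth}) follows.

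Each derivative at $y=0$ of the integral over $O(3)$ is an $O(3)$-invariant polynomial in $\xi_1,\xi_2,\xi_3$. By the first fundamental theorem for the orthogonal group \cite[Chapter II]{W}, every such polynomial is a polynomial in the products $\xi_k\cdot\xi_l$. This identity between polynomials holds for complex vectors too. By (\ref{gram}), the derivative is thus a polynomial in $\mu^3$ and $\beta^4$. In view of (\ref{gap}), $\partial^\alpha v_{\mu,\beta}(0)$ contains only monomials $\mu^k\beta^l$ with $k\equiv0$ or $1\ (\mathrm{mod}\ 3)$ and $l\in\Lambda'$. In $w_{\mu,\beta}$ only the even $k$ survive, and these belong to $\Lambda$.
\end{proof}

The sets $\Lambda$ and $\Lambda'$ have densities $1/3$ and $1/4$. The next lemma uses this to recover the coefficients of $p\in\mathcal P$ from its values on the positive quadrant, as in theorems of M\"untz type on a half-line (compare \cite{F}). For $p=\sum c_{kl}\mu^k\beta^l$ we write
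\[
\|p\|_r=\sum_{k,l}|c_{kl}|r^{k+l}.
\]

\begin{lemma}\label{muntz}
Let $1<\vartheta<3/2$. There is $C_0=C_0(\vartheta)>0$ such that, for all $p\in\mathcal P$, $r>0$ and $A\ge1$,
\begin{equation}\label{coef}
\|p\|_r\le e^{C_0A}\int_0^\infty\!\!\int_0^\infty|p(rt,r\tau)|\,\big(t\tau e^{-t^\vartheta-\tau^\vartheta}\big)^A\,\frac{dt\,d\tau}{t\tau}.
\end{equation}
\end{lemma}

\begin{proof}
For $k\in\Lambda$, choose $k'\in\Lambda$ in the other residue class mod $6$. Then $\omega=e^{i\pi(k'-k)/3}$ is a primitive cube root of unity. On $I=[-\pi/3,\pi/3]$ define
\[
\sigma_k(\phi)=\frac{3e^{ik\phi}}{\pi(1-\omega)}\big(\mathbf 1_{[-\pi/3,0)}(\phi)-\omega\mathbf 1_{[0,\pi/3]}(\phi)\big).
\]
For $m\in\Lambda$,
\[
\int_I\sigma_k(\phi)e^{-im\phi}d\phi=\frac{e^{i\pi(m-k)/3}-\omega}{1-\omega}\cdot\frac3\pi\int_0^{\pi/3}e^{-i(m-k)\phi}d\phi=\delta_{km}.
\]
Indeed, the first factor vanishes if $m\equiv k'\ (\mathrm{mod}\ 6)$, and the second if $m-k$ is a nonzero multiple of $6$. For $l\in\Lambda'$, the functions $\sigma_l'(\phi)=\frac2\pi e^{il\phi}\mathbf 1_{[-\pi/4,\pi/4]}(\phi)$ have the same property with respect to $\Lambda'$. All these functions have $L^1$ norm at most $2$.

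Let $\kappa=\cos(\pi\vartheta/3)$, which is positive, and let $f(t)=t^A\exp(-At^\vartheta/\kappa)$ for $\operatorname{Re}t>0$. Then
\[
|f(te^{i\phi})|\le(te^{-t^\vartheta})^A\qquad(t>0,\ \phi\in I).
\]
By Cauchy's theorem, for $m\ge0$ and $\phi\in I$,
\[
\int_0^\infty t^mf(te^{i\phi})\frac{dt}t=e^{-im\phi}J_m,\qquad J_m=\int_0^\infty t^mf(t)\frac{dt}t\ge2^me^{-CA}.
\]
The last bound comes from integrating over $[2,3]$. Hence the function
\[
f_k(t)=\int_I\sigma_k(\phi)f(te^{i\phi})\,d\phi
\]
satisfies $|f_k(t)|\le2(te^{-t^\vartheta})^A$, and $\int_0^\infty t^mf_k\,dt/t=\delta_{km}J_k$ for $m\in\Lambda$. Define $\tilde f_l$ in the same way from $\sigma_l'$. Then
\[
c_{kl}\,r^{k+l}J_kJ_l=\int_0^\infty\!\!\int_0^\infty p(rt,r\tau)f_k(t)\tilde f_l(\tau)\frac{dt\,d\tau}{t\tau}.
\]
Taking absolute values, dividing by $J_kJ_l$ and summing over $k,l$, we get (\ref{coef}).
\end{proof}

The integral in (\ref{coef}) reaches the coordinate axes, where (\ref{growth}) is not available. The main step is to absorb the part of it which lies outside a fixed cone.

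\begin{proposition}\label{moment}
Let $1<\theta<3/2$. There are $M>1$, $c>0$ and a nonzero real measure $\mathfrak m$ on $\Gamma_M$ such that
\begin{equation}\label{meas}
\int e^{c\mu^\theta}d|\mathfrak m|<\infty\qquad\text{and}\qquad\int p\,d\mathfrak m=0\quad\text{for all }p\in\mathcal P .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\vartheta\in(\theta,3/2)$. With $C_0$ from Lemma \ref{muntz}, put
\[
\eta=\frac1{2C_0},\qquad W(t)=t\exp\big(\eta^{-1}t^\theta-t^\vartheta\big).
\]
The function $W$ is bounded, tends to $0$ at $0$ and at $\infty$, and is integrable for $dt/t$. So we can fix $K>1$ such that, outside the square $S=[1/K,K]^2$, the function $e^{C_0}W(t)W(\tau)$ is at most $1$ and has integral at most $1/2$ for $dt\,d\tau/(t\tau)$. Then fix $r_0\ge2K$ with $\eta r_0^\theta\ge1$, and set
\[
M=K^2,\qquad c=\tfrac12K^{-\theta},\qquad\Gamma'=\Gamma_M\cap\{\mu\ge2\}.
\]
For $p\in\mathcal P$ the two quantities
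\[
N(p)=\sup_{r\ge r_0}e^{-r^\theta}\|p\|_r,\qquad N'(p)=\sup_{\Gamma'}e^{-c\mu^\theta}|p(\mu,\beta)|
\]
are finite, because $p$ is a polynomial. We claim that
\begin{equation}\label{absorb}
N(p)\le2N'(p).
\end{equation}

Let $r\ge r_0$. Apply (\ref{coef}) with $A=\eta r^\theta\ge1$, multiply by $e^{-r^\theta}$, and split the integral between $S$ and its complement. For all $t,\tau>0$,
\[
|p(rt,r\tau)|\le\|p\|_{r\max(1,t,\tau)}\le N(p)\,e^{r^\theta(1+t^\theta+\tau^\theta)} .
\]
So the complement of $S$ contributes at most
\[
N(p)\iint_{(0,\infty)^2\setminus S}\big(e^{C_0}W(t)W(\tau)\big)^A\frac{dt\,d\tau}{t\tau}\le\frac12N(p).
\]
For $(t,\tau)\in S$ we have $(rt,r\tau)\in\Gamma'$ and $c(rt)^\theta\le r^\theta/2$. Hence $|p(rt,r\tau)|\le N'(p)e^{r^\theta/2}$ there. Moreover $e^{C_0A}=e^{r^\theta/2}$, and
\[
\int_0^\infty(te^{-t^\vartheta})^A\frac{dt}t\le\int_0^\infty e^{-t^\vartheta}dt\le1 .
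\]
So $S$ contributes at most $N'(p)$. Taking the supremum over $r$ gives $N(p)\le\frac12N(p)+N'(p)$, which is (\ref{absorb}).

It follows that
\[
|p(1,1)|\le\|p\|_{r_0}\le2e^{r_0^\theta}N'(p).
\]
The functions $e^{-c\mu^\theta}p$ are continuous on $\Gamma'$ and vanish at infinity. By the Hahn--Banach and Riesz theorems, there is a finite real measure $\mathfrak m_0$ on $\Gamma'$ with
\[
p(1,1)=\int_{\Gamma'}p\,e^{-c\mu^\theta}d\mathfrak m_0\quad\text{for all }p\in\mathcal P .
\]
The measure $\mathfrak m=\delta_{(1,1)}-e^{-c\mu^\theta}\mathfrak m_0$ satisfies (\ref{meas}). It is not zero, since $(1,1)\in\Gamma_M\setminus\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Choose $\theta\in(1,3/2)$ so close to $3/2$ that the number $\gamma_0$ defined by $1/\gamma_0=1/\theta-1/3$ exceeds $\gamma$. With $\mathfrak m$ from Proposition \ref{moment}, let
\[
u(g)=\int_{\Gamma_M}w_{\mu,\beta}(g)\,d\mathfrak m(\mu,\beta).
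\]
Since $\theta>1$, (\ref{growth}) and (\ref{meas}) allow us to differentiate under the integral sign any number of times, on all of $\G$. By Lemma \ref{modes} and (\ref{meas}), $u$ is real, smooth and harmonic, and $\partial^\alpha u(0)=0$ for every $\alpha$.

To see that $u\not\equiv0$, set $x=0$ and $y_1=0$. Changing the sign of $\mu$ amounts to applying a reflection to $(\xi_2,\xi_3)$, so
\[
u(0,0,y_2,y_3)=2\psi(0)\int_{\Gamma_M}\int_{O(3)}e^{i(R\xi_2\cdot y_2+R\xi_3\cdot y_3)}\,dR\,d\mathfrak m .
\]
The double integral is the Fourier transform of a finite measure on $\R^3\times\R^3$. The image of that measure under the map
\[
(\zeta_2,\zeta_3)\mapsto\big((|\zeta_3|/2)^{1/3},\ |\zeta_2|^{1/2}\big)
\]
is $\mathfrak m\neq0$. Hence the Fourier transform is not identically zero.

It remains to prove (\ref{decay}). Write $w=w_{\mu,\beta}=\sum_{d\ge0}w^{(d)}$, where $w^{(d)}$ is the part of the Taylor series which is $D_r$-homogeneous of degree $d$. By Lemma \ref{modes} and (\ref{meas}), $\int w^{(d)}d\mathfrak m=0$. For $(\mu,\beta)\in\Gamma_M$ and $g\in\G$, the function $z\mapsto w(D_zg)=\sum z^dw^{(d)}(g)$ is entire, and is bounded by $C\exp(C(\mu\|g\||z|)^3)$. Cauchy's estimates give $|w^{(0)}|\le C$ and, for a suitable constant $C_1$,
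\[
|w^{(d)}(g)|\le C(\rho\,d^{-1/3})^d\quad(d\ge1),\qquad\rho=C_1\mu\|g\| .
\]
We deduce that, for $\|g\|\le1$ and $n\ge1$,
\begin{equation}\label{rem}
\Big|w(g)-\sum_{d<n}w^{(d)}(g)\Big|\le Ce^{C\mu}\big(C\rho\,n^{-1/3}\big)^n .
\end{equation}
Indeed, if $2\rho\le n^{1/3}$, we sum the tail of the series. If $2\rho>n^{1/3}$, we use $|w(g)|\le Ce^{C\mu}$ together with the bound
\[
(\rho\,d^{-1/3})^d=(\rho\,n^{-1/3})^d(n/d)^{d/3}\le(2\rho\,n^{-1/3})^ne^n\qquad(1\le d<n).
\]

By (\ref{meas}), $\int\mu^ne^{C\mu}d|\mathfrak m|\le C^{n+1}n^{n/\theta}$. Integrating (\ref{rem}) we therefore obtain
\[
|u(g)|\le C_2\big(C_2\|g\|\,n^{1/\gamma_0}\big)^n\quad\text{for all }n\ge1 .
\]
For small $\|g\|$, the choice $n=\lfloor(eC_2\|g\|)^{-\gamma_0}\rfloor$ gives $|u(g)|\le C_2e^{-n}$. Since $\gamma_0>\gamma$, (\ref{decay}) follows.
\end{proof}

\begin{corollary}\label{cor}
Every sublaplacian on a free Carnot group of rank $q\ge4$ and step $s\ge3$ has a nonzero entire harmonic function which vanishes to infinite order at the origin. For this function, and for that of Theorem \ref{flat}, there is no constant $C$ such that
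\begin{equation}\label{doubling}
\int_{\|g\|<2r}u^2\le C\int_{\|g\|<r}u^2\quad\text{for all small }r .
\end{equation}
\end{corollary}

\begin{proof}
Let $\sum_{j=1}^qZ_j^2$ be the sublaplacian. By freeness there is a surjective homomorphism $\pi$ onto $\G$ whose differential maps $Z_j$ to $X_j$ for $j\le4$, and to $0$ for $j>4$. If $u$ is given by Theorem \ref{flat}, then $u\circ\pi$ is harmonic, nonzero, and vanishes to infinite order at the origin.

Iterating (\ref{doubling}), a function with a zero of infinite order at the origin would vanish in a neighborhood of it. Theorem \ref{lower} excludes this.
\end{proof}

\begin{remark}
Garofalo and Rotz \cite{GR} proved that a locally bounded Almgren frequency implies the doubling condition. So these harmonic functions have unbounded frequency at the origin. They are also stationary solutions to (\ref{op}) with constant coefficients. Hence, in step three and in every higher step, the right hand side of (\ref{lb}) cannot be replaced by a power of $r$, even with an exponent depending on the solution.
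\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} V. Arya, D. Kumar, Carleman estimates for sub-Laplacians on Carnot groups, Anal. Math. Phys. 13 (2023); arXiv:2205.02059.

\bibitem{Ba} H. Bahouri, Non prolongement unique des solutions d'op\'erateurs ``somme de carr\'es'', Ann. Inst. Fourier 36 (1986), no. 4, 137--155.

\bibitem{Ban} A. Banerjee, Sharp vanishing order of solutions to stationary Schr\"odinger equations on Carnot groups of arbitrary step, arXiv:1701.04080.

\bibitem{BG} M. S. Baouendi, C. Goulaouic, Nonanalytic-hypoellipticity for some degenerate elliptic operators, Bull. Amer. Math. Soc. 78 (1972), 483--486.

\bibitem{Be} A. Bella\"iche, The tangent space in sub-Riemannian geometry, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996, 1--78.

\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969), no. 1, 277--304.

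\bibitem{Br} M. Bramanti, Space regularity for evolution operators modeled on H\"ormander vector fields with time dependent measurable coefficients, arXiv:1903.07327.

\bibitem{Ch} M. Christ, Certain sums of squares of vector fields fail to be analytic hypoelliptic, Comm. Partial Differential Equations 16 (1991), 1695--1707.

\bibitem{F} W. H. J. Fuchs, On the closure of $\{e^{-t}t^{a_\nu}\}$, Proc. Cambridge Philos. Soc. 42 (1946), 91--105.

\bibitem{G} N. Garofalo, A note on monotonicity and Bochner formulas in Carnot groups, arXiv:2204.13073.

\bibitem{GL} N. Garofalo, E. Lanconelli, Frequency functions on the Heisenberg group, the uncertainty principle and unique continuation, Ann. Inst. Fourier 40 (1990), no. 2, 313--356.

\bibitem{GR} N. Garofalo, K. Rotz, Frequency of harmonic functions in Carnot groups and for operators of Baouendi type, arXiv:1212.6061; see also Properties of a frequency of Almgren type for harmonic functions in Carnot groups, Calc. Var. Partial Differential Equations 54 (2015).

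\bibitem{GT} A. Gilioli, F. Treves, An example in the solvability theory of linear PDE's, Amer. J. Math. 96 (1974), 367--385.

\bibitem{H} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, 2nd ed., Springer, 1990.

\bibitem{K} N. V. Krylov, H\"ormander's theorem for parabolic equations with coefficients measurable in the time variable, SIAM J. Math. Anal. 46 (2014), 854--870.

\bibitem{LL} C. Laurent, M. L\'eautaud, Tunneling estimates and approximate controllability for hypoelliptic equations, Mem. Amer. Math. Soc. 276 (2022); arXiv:1703.10797.

\bibitem{S} J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque 95 (1982).

\bibitem{T} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. Partial Differential Equations 20 (1995), 855--884.

\bibitem{W} H. Weyl, The Classical Groups, Princeton University Press, 1939.

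\end{thebibliography}

\end{document}
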